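\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ztop}{Z_{\mathrm{top},f}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{A short proof of the monodromy conjecture\\
for non-degenerate hypersurfaces\footnote{{\bf Mathematics Subject
Classification:} 14M25, 32S40, 13F55}}
\author{Claude}
\date{Autonomous unpublished manuscript}

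\begin{document}
\maketitle

\begin{abstract}
The Denef--Loeser conjecture predicts that every pole of the topological zeta
function of a hypersurface singularity gives a monodromy eigenvalue at some
nearby point. Esterov, Lemahieu and Takeuchi established it, together with a
polyhedral refinement, for Newton non-degenerate singularities in four variables.

We give a short proof of both statements, valid in any number of variables.

No classification of facets is involved. We triangulate the Newton polyhedron and
express the zeta function by intersection numbers in the face ring of the
triangulation. The absence of an eigenvalue gives a relation in this ring, and
that relation removes the pole.
\end{abstract}

\tableofcontents

\section{Introduction}

By work of Malgrange, a pole $s_0$ of an archimedean zeta function of $f$ gives
an eigenvalue $\exp(2\pi i s_0)$ of the Milnor monodromy of $f$. Igusa expected
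the same of $p$-adic zeta functions, and Denef and Loeser \cite{DL} conjectured it
for their topological zeta function $\Ztop(s)$. The conjecture holds for plane
curves \cite{L1} and is open in general; see \cite{E2} for a recent account.

For singularities that are non-degenerate with respect to their Newton polyhedra,
there are explicit formulas for $\Ztop$ and for the monodromy at the origin. Both
contain many cancellations, and the problem is to match them. Loeser \cite{L2}
did so under non-resonance conditions. Lemahieu and Van Proeyen \cite{LV} settled
the case of three variables; see \cite{BV,Q} for its $p$-adic and motivic versions.
Esterov, Lemahieu and Takeuchi \cite{ELT} treated four variables, including the
polyhedral version of the conjecture from \cite{E1}. Their proof classifies the
configurations of facets that give no pole, and finds an eigenvalue in each of the
other cases. Some of its intermediate statements needed correction
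\cite{LPS,ELTc,Se}. Larson, Payne and Stapledon \cite{LPS} proved the motivic
conjecture in every dimension for simplicial Newton polyhedra.

The purpose of this paper is to replace the case analysis of \cite{ELT} by one
computation, which is insensitive to the dimension and to the shape of the faces.

\begin{theorem}\label{main}
Let $f:(\CC^n,0)\to(\CC,0)$ be a non-degenerate holomorphic germ, with $n$
arbitrary, and let $s_0$ be a pole of $\Ztop(s)$. Then $\exp(2\pi i s_0)$ is a
monodromy eigenvalue of $f$ at points of $f^{-1}(0)$ arbitrarily close to the
origin. It is also a tropical nearby monodromy eigenvalue of the Newton polyhedron
of $f$ (Definition \ref{tne}).
\end{theorem}

The case $n=4$ is the main theorem of \cite{ELT}. To our knowledge, the statement
for arbitrary Newton polyhedra is new when $n\ge5$. We make no claim about motivic
or $p$-adic zeta functions, or about Bernstein--Sato polynomials.

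Section \ref{s2} fixes the terminology. The proof then takes three steps.

In Section \ref{s3} we triangulate the Newton polyhedron and write $\Ztop$ as a sum
of intersection numbers in the face ring. There is one term for each minimal
simplex $M$ whose linear span contains $(1,\dots,1)$, and it is responsible for a
single candidate pole (Corollary \ref{local}).

In Section \ref{s4} we attach to $M$ an integer $h(E_M)\ge0$, the value at $1$ of a
local $h$-polynomial. If this integer is zero, so is the term of $M$ (Theorem
\ref{fake}).

In Section \ref{s5} we show that $h(E_M)$ is one of the summands in a sum of
non-negative integers that counts nearby eigenvalues. Section \ref{s6} puts the
steps together, and the Appendix proves two known lemmas on face rings.

The closest earlier work is \cite{LPS}. Non-negative formulas for eigenvalue
multiplicities in terms of local $h$-polynomials are due to Stapledon \cite{Sp} and
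to \cite{LPS}, and Proposition \ref{count} is a variant of them. From \cite{LPS} we
also take the face of $M$ singled out by non-integral coefficients, and the idea of
dividing the other vertices into two groups, each of which makes that face interior.
The cancellation for pyramids of height one goes back to \cite{LV}. The need to
look beyond generic points of coordinate planes was discovered in \cite{ELT,E1};
the slices of Section \ref{s5} are an elementary substitute for the tropical
characteristic classes of \cite{E1}. Triangulations of the region under a Newton
polyhedron were used by Aluffi \cite{Al} to compute Segre classes. The new points
are the formula of Section \ref{s3}, its use in Theorem \ref{fake}, and the
treatment of unbounded faces. No result of \cite{ELT,E1,LPS} enters the proof.

\begin{remark}
Earlier proofs turn the absence of an eigenvalue into a description of the shape of
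certain facets, and then show that such shapes give no pole. We skip the
description. The absence of an eigenvalue is used as a relation in the ring in which
the zeta function is computed.
\end{remark}

\section{The monodromy conjecture for the topological zeta function}\label{s2}

\subsection{The conjecture}

Let $f:(\CC^n,0)\to(\CC,0)$ be a non-zero holomorphic germ and $\pi$ an embedded
resolution of $f^{-1}(0)$. Let $D_j$ be the components of $(f\circ\pi)^{-1}(0)$, and
let $N_j$ and $\nu_j-1$ be the orders of $f\circ\pi$ and of
$\pi^*(dx_1\wedge\dots\wedge dx_n)$ along $D_j$. Denote by $D_I^\circ$ the set of
points lying on exactly the components $D_j$, $j\in I$. Then
\[
\Ztop(s)=\sum_{I\neq\emptyset}\chi\bigl(D_I^\circ\cap\pi^{-1}(0)\bigr)
\prod_{j\in I}\frac1{N_js+\nu_j}.
\]
The conjecture of \cite{DL} says that, for every pole $s_0$, the number
$t_0=\exp(2\pi is_0)$ is an eigenvalue of the monodromy on the cohomology of the
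Milnor fiber $\mathcal F_x$ at some point $x\in f^{-1}(0)$ near $0$. We take Milnor
fibers in closed balls, and Euler characteristics with compact supports.

The eigenvalue $1$ always occurs on $H^0$. For a root of unity $t_0\ne1$, let
$\mu(x)$ be the order at $t=t_0$ of the monodromy zeta function
\[
\zeta_{f,x}(t)=\prod_j\det\bigl(1-t\cdot\text{monodromy}\mid
H^j(\mathcal F_x;\CC)\bigr)^{(-1)^j},
\]
and put $\mu(x)=0$ if $f(x)\neq0$. If $\mu(x)\ne0$, then $t_0$ and its conjugate
$t_0^{-1}$ are eigenvalues at $x$.

\subsection{The topological zeta function and Newton polyhedra}

Write $[n]=\{1,\dots,n\}$ and $\one=(1,\dots,1)$, and let $e_1,\dots,e_n$ be the
standard basis. For $I\subset[n]$, let $\RR^I$ be the coordinate subspace, $\pi_I$
the projection \emph{along} $\RR^I$, and $u_I$ the restriction of a covector $u$ to
$\RR^I$. Inequalities between vectors are coordinatewise. The symbol $\Vol$ denotes
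the normalized lattice volume of a polytope in its affine span. It equals $1$ for a
point, and we put $\Vol(\emptyset)=1$.

The Newton polyhedron $\Gamma$ of $f=\sum c_vx^v$ is the convex hull of the sets
$v+\RR^n_+$ with $c_v\ne0$. For a face $\tau$ put $f_\tau=\sum_{v\in\tau}c_vx^v$. The
germ is \emph{non-degenerate} if, for each compact face $\tau$, the polynomial
$f_\tau$ has no critical zero in $(\CC^*)^n$.

Let $N(u)=\min_{v\in\Gamma}\langle u,v\rangle$ for $u\in\RR^n_+$, and let $\tau^\circ$
be the cone dual to a face $\tau$. For $s>0$ and $\nu\in\RR^n_{>0}$ put
\[
J_\tau(s,\nu)=\int_{\tau^\circ}e^{-sN(u)-\langle u,\nu\rangle}\,du,
\]
where $du$ gives covolume $1$ to the lattice in the span of $\tau^\circ$. This is a
rational function of $(s,\nu)$. Summing over compact faces, define
\begin{equation}\label{DL}
Z(s,\nu)=\sum_{\dim\tau=0}J_\tau(s,\nu)+\frac s{s+1}\sum_{\dim\tau\ge1}
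(-1)^{\dim\tau}\Vol(\tau)J_\tau(s,\nu).
\end{equation}

\begin{theorem}[{Denef--Loeser \cite[Section 5]{DL}}]
If $f$ is non-degenerate, then $\Ztop(s)=Z(s,\one)$.
\end{theorem}

The proof in \cite{DL}, by toric resolution, applies equally to polynomials and to
germs.

\subsection{Nearby eigenvalues and Newton polyhedra}\label{s23}

A \emph{$V$-facet} is a facet $\tau$, bounded or not, of a non-empty polyhedron
$\Gamma\cap\RR^S$, $S\subset[n]$, whose affine span misses the origin. This span has
an equation $\langle a,v\rangle=N(\tau)>0$ with $a\in\ZZ^S_+$ primitive. We associate
with $\tau$ the following data:
\[
S=S(\tau),\qquad a=a(\tau),\qquad K=K(\tau)=\{i\in S: a_i=0\},\qquad
L_\tau=\ZZ^S/\ZZ a.
\]
Thus $\dim\tau=|S|-1$, and the recession cone of $\tau$ is $\RR^K_+$. We say that
$\tau$ \emph{contributes to $t_0$} if $t_0^{N(\tau)}=1$.

A covector $u\in L_\tau\otimes\RR$ with $u_K>0$ attains its minimum on $\tau$ along a
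compact face $\tau^u$. The covectors with $\dim\tau^u=d$, weighted by $\Vol(\tau^u)$,
form a weighted fan $[\tau]^d$ of dimension $\dim\tau-d$. Let $p_*[\tau]^d$ be its
direct image under $p:u\mapsto u_K$. As usual, cones whose dimension drops are
discarded, and the weight of any other cone is multiplied by the index of the image
of its lattice in the lattice of its image.

\begin{definition}[after Esterov \cite{E1}]\label{tne}
A root of unity $t_0\ne1$ is a \emph{tropical nearby monodromy eigenvalue} of
$\Gamma$ if, for some $K\subset[n]$ and $k\ge0$, the $k$-dimensional weighted fan
\[
\Phi_{K,k}=\sum_{\substack{\tau\text{ contributes to }t_0\\K(\tau)=K}}
(-1)^{\dim\tau-k}\,p_*[\tau]^{\dim\tau-k}
\]
in $\RR^K_{>0}$ is non-zero. The trivial eigenvalue $1$ is always counted as tropical.
\end{definition}

This is our own rendering of the construction of \cite{E1}, and the polyhedral part
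of Theorem \ref{main} is meant in this sense. One writes A'Campo's formula for a
toric resolution, and replaces each Euler characteristic by the direct image of the
tropical characteristic class of the stratum. For the stratum of $\tau$ this class is
$\sum_d(-1)^d[\tau]^d$. For $K=\emptyset$ one recovers Varchenko's formula \cite{V}
for $\mu(0)$.

\section{Candidate poles of the topological zeta function and triangulations}
\label{s3}

\subsection{The triangulation}\label{s31}

Fix $\omega\in\ZZ^n_{>0}$ outside a finite union of hyperplanes, so that the following
holds for all $I\subset[n]$ and all compact faces $\sigma$ of $\Gamma$.
\begin{itemize}
\item[(G)] If some covector $u$ with $u_I=\omega_I$ is constant on $\sigma$, then
$\pi_I$ is injective on the affine span of $\sigma$.
\end{itemize}
This is possible: when $\pi_I$ is not injective there, the restrictions $u_I$ of the
covectors constant on $\sigma$ form a proper subspace.

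Let $\hat\Gamma\subset\RR^{n+1}$ be the cone generated by the vectors $\hat v=(v,1)$,
for the vertices $v$ of $\Gamma$, and by the vectors $\hat e_i=(e_i,0)$. Every face
$\tau$ of $\Gamma$ gives a face $\hat\tau$ of $\hat\Gamma$. We have
\[
\hat\Gamma=\{(w,t): w\in\RR^n_+,\ 0\le t\le\ell(w)\},\qquad
\ell(w)=\min_{\tau}\frac{\langle a(\tau),w\rangle}{N(\tau)},
\]
where $\tau$ runs over the $V$-facets with $S(\tau)=[n]$.

Consider the system of inequalities in $(u,m)\in\RR^n\times\RR$
\begin{equation}\label{cells}
\langle u,v\rangle\ge m\ \text{ for all vertices }v,\qquad u_i\ge\omega_i\
\text{ for all }i.
\end{equation}
Each solution defines a cell, generated by the vectors $\hat v$ and $\hat e_i$ whose
inequalities are equalities. These cells form a regular subdivision of $\hat\Gamma$.
On a face of $\hat\Gamma$ it induces the subdivision given by the same rule, applied
to the generators of that face \cite[Chapter 2]{DRS}. Refine it to a simplicial fan
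without adding rays, restrict to the graph of $\ell$, and project to $\RR^n$. The
result is a simplicial fan $\Delta$ with support $\RR^n_+$.

We regard $\Delta$ as a simplicial complex on the generators of its rays. These are
the vertices of $\Gamma$, called \emph{finite}, and the vectors $e_i$ whose axis
misses $\Gamma$, called \emph{infinite}. The function $\ell$ is linear on each cone.
It equals $1$ at finite vertices and $0$ at infinite ones. A simplex is \emph{finite}
if all its vertices are. Since $u>0$ in \eqref{cells}, each finite simplex lies in a
compact face of $\Gamma$. Hence \emph{the finite simplices triangulate the compact
faces of $\Gamma$.}

The \emph{support} $\supp F$ of a set of vertices is the set of coordinates that are
non-zero on at least one of them. We call $F$ \emph{interior} if $\supp F=[n]$.

\subsection{The zeta function in the face ring}

Let $A=\QQ[y_v]/(y^F:F\notin\Delta)$ be the face ring of $\Delta$, with one variable
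for each vertex, where $y^F=\prod_{v\in F}y_v$. For a maximal simplex $G$, define
linear functions $y_{v,G}$ by $\nu=\sum_{v\in G}y_{v,G}(\nu)\,v$, and put $y_{v,G}=0$
for $v\notin G$. Substituting them into $b\in A$ gives a polynomial $b_G(\nu)$. The
elements
\[
\theta_i=\sum_v v_i\,y_v,\qquad \ell=\sum_{v\text{ finite}}y_v
\]
give, in this way, the coordinate $\nu_i$ and the linear pieces $\ell_G$ of the
function $\ell$. For $b\in A$, and for fractions where this makes sense, put
\[
\int b=\sum_{G\text{ maximal}}\frac{b_G(\nu)}{|\det G|\prod_{v\in G}y_{v,G}(\nu)}.
\]
Finally, let
\[
R=\sum_{F\text{ finite}}(-1)^{|F|}\Vol(F)^2\,y^F\in A,
\]
where the empty simplex is included.

\begin{proposition}\label{formula}
We have
$\displaystyle (s+1)Z(s,\nu)=\frac1{\nu_1\cdots\nu_n}-s\int\frac R{s+\ell}$.
\end{proposition}

\begin{proof}
For a full-dimensional polyhedral cone $C$ in a space with a lattice, let
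$\Omega_C(\xi)$ be the rational function that equals
$\int_{C^\vee}e^{-\langle u,\xi\rangle}du$ for $\xi$ inside $C$. It is zero if $C$
contains a line. If $C$ is generated by a basis $g_1,\dots,g_r$, then
$\Omega_C(\sum\xi_jg_j)=1/(|\det(g_1,\dots,g_r)|\,\xi_1\cdots\xi_r)$. Moreover,
$\Omega_C$ is additive under decompositions of $C$ into cones with disjoint
interiors, because both duality and exponential integrals are valuations
\cite[Chapters 5 and 8]{Ba}. In particular $\int1=1/(\nu_1\cdots\nu_n)$.

Put $o=(0,\dots,0,1)\in\RR^{n+1}$. For a maximal simplex $G$, let $C_G$ be the cone
generated by $o$ and the $\hat v$, $v\in G$. The orthant $\RR^{n+1}_+$ decomposes into
$\hat\Gamma$ and the cones $C_G$.

Let $F\neq\emptyset$ be a finite simplex and $\tau$ the smallest face of $\Gamma$
containing it. Take the tangent cones of this decomposition at the point
$\sum_{v\in F}\hat v$, and divide by the span of the $\hat v$, $v\in F$. We evaluate
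$\Omega$ at the image of $\xi=(\nu,-s)$.
\begin{itemize}
\item The orthant gives $0$, since its tangent cone contains the line through $o$.
\item The cone $\hat\Gamma$ gives $0$ if $\dim F<\dim\tau$, again because of a line.
If $\dim F=\dim\tau$, the dual cone is $\{(u,-N(u)):u\in\tau^\circ\}$, and we get
$J_\tau(s,\nu)$.
\item The cone $C_G$ occurs only if $G\supset F$. It becomes a simplicial cone of
determinant $|\det G|/\Vol(F)$. Since $\xi=\sum_{v\in G}y_{v,G}\hat v-(s+\ell_G)o$, it
gives
\[
-\frac{\Vol(F)}{|\det G|\,(s+\ell_G)\prod_{v\in G\setminus F}y_{v,G}}.
\]
\end{itemize}
By additivity, $\int\Vol(F)\,y^F/(s+\ell)$ equals $J_\tau$ if $\dim F=\dim\tau$, and
$0$ otherwise. The volumes of the full-dimensional simplices in $\tau$ add up to
$\Vol(\tau)$. So, for each $d\ge0$,
\[
\sum_{\dim\tau=d}\Vol(\tau)J_\tau=\int\frac1{s+\ell}\sum_{|F|=d+1}\Vol(F)^2y^F,
\]
with $\tau$ compact and $F$ finite. The terms of $R$ with $|F|\le1$ add up to
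$1-\ell$. Hence \eqref{DL} becomes
\[
(s+1)Z=\int\frac{(s+1)\ell+s(1-\ell-R)}{s+\ell}=\int1-s\int\frac R{s+\ell}.\qedhere
\]
\end{proof}

\subsection{Diagonal simplices}

We cannot put $\nu=\one$ term by term, since some $y_{v,G}$ may vanish there. We first
group the terms, using the following fact, which is proved in the Appendix.

\begin{lemma}[cf.\ Brion \cite{Br}]\label{poly}
If $F$ is interior and $b\in A$, then $\int y^Fb$ is a polynomial in $\nu$.
\end{lemma}

Let $\deg(y^Fb)$ be the constant term of this polynomial, and extend $\deg$ by
linearity. It depends only on the homogeneous part of degree $n$, so $b$ may be a
formal power series. Since $\int\theta_i\,y^Fb=\nu_i\int y^Fb$, we have
\begin{equation}\label{kill}
\deg(\theta_i\,y^Fb)=0\qquad\text{for interior }F.
\end{equation}

\begin{definition}
A simplex $M\in\Delta$ is \emph{diagonal} if $\one=\sum_{v\in M}\lambda_vv$ with all
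$\lambda_v\neq0$. We then put $\lambda_v=0$ for $v\notin M$, and
$\alpha_M=\sum_{v\text{ finite}}\lambda_v$.
\end{definition}

A diagonal simplex is interior. For $b\in A$ the element $y^Mb(\lambda+y)\in A$ is
well defined, because $y^M\prod_{v\in F}(\lambda_v+y_v)$ is a multiple of
$y^{M\cup F}$, which is zero for $F\notin\Delta$.

\begin{corollary}\label{local}
We have $(s+1)Z(s,\one)=1-s\sum_MZ_M(s)$, where $M$ runs over the diagonal simplices
and
\[
Z_M(s)=\deg\frac{y^M\,R(\lambda+y)}{(s+\alpha_M+\ell)\prod_{v\in M}(\lambda_v+y_v)}.
\]
Here the fraction is expanded in powers of $y$, so $Z_M$ is a polynomial in
$1/(s+\alpha_M)$.
\end{corollary}

\begin{proof}
Each maximal simplex $G$ has exactly one diagonal face, namely
$M=\{v:y_{v,G}(\one)\ne0\}$, and $y_{v,G}(\one+\eta)=\lambda_v+y_{v,G}(\eta)$. Let $B_M$
be the fraction in the statement. The terms with $G\supset M$ in $\int R/(s+\ell)$,
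evaluated at $\nu=\one+\eta$, add up to $\int B_M$ evaluated at $\eta$. Indeed, the
factor $y^M$ removes all other $G$ from $\int B_M$.

Fix a generic $s>0$, and let $\eta\to0$ along a generic line. By Lemma \ref{poly}, the
Laurent expansion of $\int B_M$ on this line has no negative powers, and its constant
term is $\deg B_M$. Since $Z(s,\nu)$ is continuous at $\nu=\one$, the claim follows
from Proposition \ref{formula}.
\end{proof}

\begin{example}
Let $f=x_1x_2+x_3^k$, with vertices $v=(1,1,0)$ and $w=(0,0,k)$. The maximal simplices
are $\{v,w,e_1\}$ and $\{v,w,e_2\}$, and $R=(1-y_v)(1-y_w)$. The only diagonal simplex
is $M=\{v,w\}$, with $\lambda_v=1$ and $\lambda_w=1/k$. From $\deg(y_v^2y_w)=-1/k$ we
get $Z_M=(k-1)/(ks+k+1)$, so
\[
\Ztop(s)=\frac{s+k+1}{(s+1)(ks+k+1)}.
\]
\end{example}

\section{Fake poles of the topological zeta function}\label{s4}

\subsection{Local face numbers}

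For a non-empty set $E$ of vertices and $S\subset[n]$, let $n_E(S)$ be the number of
simplices $G\in\Delta$ with $E\subset G\subset\RR^S$ and $|G|=|S|$. Put
\[
h(E)=\sum_{S\subset[n]}(-1)^{n-|S|}\,n_E(S).
\]
This is zero if $E\notin\Delta$. Otherwise it is the value at $1$ of the local
$h$-polynomial of $\Delta$ relative to $E$. The next lemma belongs to the theory of
these polynomials \cite{St1,At,LPS2}; the Appendix contains a proof.

\begin{lemma}\label{stanley}
We have $h(E)\ge0$. If $h(E)=0$ and $F\supset E$ is an interior simplex, then
$y^F=\sum_i\theta_i\,y^Eb_i$ for some $b_i\in A$.
\end{lemma}

\subsection{Cancellation of contributions}

For a diagonal simplex $M$, let
\[
E_M=\{v\in M:\ \lambda_v\notin\ZZ\ \text{ or }\ v\text{ is infinite}\}.
\]
This set is non-empty when $\alpha_M\notin\ZZ$.

\begin{theorem}\label{fake}
If $\alpha_M\notin\ZZ$ and $h(E_M)=0$, then $Z_M=0$.
\end{theorem}

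\begin{proof}
For a finite simplex $T$ put $c_T=\sum_{F\subset T}(-1)^{|T|-|F|}\Vol(F)^2$. M\"obius
inversion gives $\Vol(F)^2=\sum_{T\subset F}c_T$, that is,
\begin{equation}\label{moebius}
R=\sum_{T\text{ finite}}(-1)^{|T|}c_T\;y^T
\prod_{v\text{ finite},\ v\notin T}(1-y_v)\qquad\text{in }A.
\end{equation}
Call $v\in T$ an \emph{apex} of $T$ if some coordinate equals $1$ at $v$ and $0$ at all
other vertices of $T$. In that case $\Vol(F\cup\{v\})=\Vol(F)$ for all
$F\subset T\setminus\{v\}$, so $c_T=0$. It therefore suffices to fix a simplex $T$
without an apex, and to show that its term in \eqref{moebius} contributes zero to
$Z_M$.

Write $E=E_M$ and $M=E\sqcup P\sqcup Q$, where $\lambda_v$ is a positive integer on $P$
and a negative integer on $Q$. Put
\[
P_1=\{v\in P\setminus T:\lambda_v=1\},\qquad U=Q\sqcup P_1\sqcup(T\setminus M).
\]
After the substitution $y\mapsto\lambda+y$, the term of $T$ has a factor $y_v$ for each
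$v\in T\setminus M$, and a factor $-y_v$ for each $v\in P_1$. Its contribution to $Z_M$
therefore has the form
\[
\deg\bigl(y^M\,y^{T\setminus M}\,y^{P_1}\,b\bigr)=\deg\bigl(y^{E\cup P}\,y^U\,b\bigr)
\]
for some power series $b$. We claim that both $E\cup P$ and $E\cup U$ are interior.

For $E\cup P$, note that each equation $1=\sum_{v\in M}\lambda_vv_i$ has a positive
term, and that this term does not come from $Q$.

For $E\cup U$, suppose that the $i$-th coordinate vanishes on
$E\cup Q\cup(T\setminus M)$. Then $1=\sum_{v\in P}\lambda_vv_i$ is a sum of non-negative
integers. So exactly one $v\in P$ has $v_i\ne0$, and for it $v_i=\lambda_v=1$. The
$i$-th coordinate vanishes at all other vertices of $M\cup T$. As $T$ has no apex,
$v\notin T$. Hence $v\in P_1$, and $i\in\supp U$.

Now Lemma \ref{stanley} gives $y^{E\cup P}=\sum_i\theta_i\,y^Eb_i$. The contribution of
$T$ is thus $\sum_i\deg(\theta_i\,y^{E\cup U}b_ib)$, which vanishes by \eqref{kill}.
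\end{proof}

\section{Eigenvalues of monodromy and non-convenient Newton polyhedra}\label{s5}

Throughout this section $\alpha\in\QQ\setminus\ZZ$ and $t_0=\exp(-2\pi i\alpha)$. For a
$V$-facet $\tau$ and $I\subset K(\tau)$, put
\[
w_I(\tau)=\sum_u\Vol(\pi_I\tau^u).
\]
The sum is over the $u\in L_\tau\otimes\RR$ such that
\begin{equation}\label{slice}
u_I=\omega_I,\qquad u_j>\omega_j\ \text{ for }j\in K(\tau)\setminus I,\qquad
\dim\tau^u=\dim\tau-|I|.
\end{equation}
By (G), a face $\tau^u$ as in \eqref{slice} is complementary to $\RR^I$ in the affine
span of $\tau$. So it determines $u$, and the sum is finite. Put $w_I(\tau)=0$ if
$I\not\subset K(\tau)$, and define
\[
m_I=\sum_{\tau\text{ contributes to }t_0}(-1)^{\dim\tau-|I|}\,w_I(\tau).
\]
We give three interpretations of these numbers: in terms of $h$, of the fans
$\Phi_{K,k}$, and of the monodromy.

\subsection{Counting lattice points}

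A \emph{box point} is a lattice point $q=\sum_{v\in E(q)}\beta_vv$ with
$E(q)\in\Delta$ and $0<\beta_v<1$. We identify infinite vertices $e_i$ with their
indices $i$.

\begin{proposition}\label{count}
For every set $I_0$ of infinite vertices,
\[
\sum_{q}h\bigl(E(q)\cup I_0\bigr)=\sum_{I\supset I_0}(-1)^{n-1-|I|}\,m_I,
\]
where $q$ runs over the box points with $\ell(q)\equiv\alpha\pmod\ZZ$.
\end{proposition}

\begin{proof}
By the definition of $h$, the left side equals
\[
\sum_S(-1)^{n-|S|}\sum_{\substack{I_0\subset G\subset\RR^S\\|G|=|S|}}r(G),\qquad
r(G)=\#\{q:E(q)\subset G,\ \ell(q)\equiv\alpha\}.
\]
If $G$ has no finite vertex, then $\ell$ vanishes on it and $r(G)=0$. Otherwise the
vectors $\hat v$, $v\in G$, lie in $\hat\tau$ for a unique $V$-facet $\tau$ with
$S(\tau)=S$, and $\ell=\langle a(\tau),\cdot\rangle/N(\tau)$ on the cone of $G$. The box
points with $E(q)\subset G$ represent the elements of $\ZZ^S/\ZZ G$. Since $a(\tau)$ is
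primitive, $\ell$ maps this group onto $N(\tau)^{-1}\ZZ/\ZZ$. So
$r(G)=|\det G|/N(\tau)$ if $\tau$ contributes to $t_0$, and $r(G)=0$ otherwise. The
determinant is taken in $\ZZ^S$.

As $|S|=\dim\tau+1$, it remains to check the following: the numbers $|\det G|/N(\tau)$,
over the maximal simplices $G$ of $\hat\tau$ whose set of infinite vertices is exactly
$I$, add up to $w_I(\tau)$.

By \eqref{cells}, a maximal cell of $\hat\tau$ is the cone over $\tau^u+\RR^I_+$, where
$u_{K(\tau)}\ge\omega_{K(\tau)}$ and $I=\{i\in K(\tau):u_i=\omega_i\}$. By (G) this sum
is direct. Hence these cells correspond to the solutions of \eqref{slice}, and the
maximal simplices in such a cell are $G=F\cup I$, with $F$ running over a triangulation
of $\tau^u$. Finally, $|\det G|=|\det\pi_IF|=N(\tau)\Vol(\pi_IF)$. Summing over $F$ and
$u$ gives the claim.
\end{proof}

\subsection{Tropical nearby eigenvalues}

\begin{proposition}\label{tropical}
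If $m_I\ne0$ for some $I$, then $t_0$ is a tropical nearby monodromy eigenvalue of
$\Gamma$.
\end{proposition}

\begin{proof}
For $K\supset I$ consider the shifted orthant
\[
\Lambda_K=\{u\in\RR^K:u_I=\omega_I,\ u_j>\omega_j\text{ for }j\in K\setminus I\}.
\]
Subdivide the finitely many $|I|$-dimensional fans $p_*[\tau]^{\dim\tau-|I|}$ with
$K(\tau)=K$ compatibly. Enlarging the set of hyperplanes avoided by $\omega$, we may
assume that $\Lambda_K$ meets them transversally and only inside maximal cones. The
intersection number with $\Lambda_K$ is then additive on these fans.

The intersection number of $p_*[\tau]^{\dim\tau-|I|}$ with $\Lambda_K$ is a sum over the
solutions $u$ of \eqref{slice}. Let $\sigma=\tau^u$, and let $\sigma^\perp\subset L_\tau$
be the lattice of covectors constant on $\sigma$. The term of $u$ is $\Vol(\sigma)$
times the index of the image of $\sigma^\perp$ in $\ZZ^I$. By duality, this is the index
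in $L_\tau^*$ of the sum of $\ZZ^I$ and the lattice parallel to $\sigma$, which equals
$\Vol(\pi_I\sigma)/\Vol(\sigma)$. So the intersection number is $w_I(\tau)$, and
\[
m_I=\sum_{K\supset I}\Phi_{K,|I|}\cdot\Lambda_K.
\]
One of the fans $\Phi_{K,|I|}$ is therefore non-zero.
\end{proof}

\subsection{Nearby singularities on slices}

We recall three standard tools.

\medskip\noindent
{\bf A'Campo's formula} (\cite{AC}; for this form see \cite[Section 6.1]{Di} and
\cite{MT}). Let $q:Y\to B$ be a proper holomorphic map of manifolds and $\varphi$ a
holomorphic function on $B$. Let $D=\bigcup D_j$ be a normal crossing divisor that
contains the zeros of $\varphi\circ q$, and let $N_j\ge0$ be the order of
$\varphi\circ q$ along $D_j$. Denote by $D_j^\circ$ the set of points of $D_j$ on no
other component. If $\mathcal F$ is the Milnor fiber of $\varphi$ at
$x\in\varphi^{-1}(0)$, then the monodromy on $H_c^*(q^{-1}(\mathcal F)\setminus D)$ has
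zeta function
\[
\prod_{N_j>0}(1-t^{N_j})^{\chi(D_j^\circ\cap q^{-1}(x))}.
\]
In particular,
$\chi(q^{-1}(\mathcal F)\setminus D)=\sum_jN_j\,\chi(D_j^\circ\cap q^{-1}(x))$.

\medskip\noindent
{\bf Toric resolution} (\cite{V,Kh}). Let $X=(\CC^*)^r\times X'$ be a torus and $q$ its
projection to the first factor. Let $g$ be a Laurent polynomial on $X'$ whose
coefficients are convergent power series in $q$. For a cocharacter $u$ of $X$ with
$q(u)\ge0$, let $g^u$ be the part of $g$ of lowest $u$-weight. Assume that $g^u$ has no
critical zero on $X$ whenever $q(u)>0$. A unimodular fan with support $\{q(u)\ge0\}$
that refines the normal fan of $g$ defines a smooth toric variety $Y\supset X$, proper
over $\CC^r$. The closure of $\{g=0\}$ is transversal to the orbits over $0$. So, over a
neighborhood of $0$, the complement $D$ of $\{g\ne0\}\subset X$ in $Y$ is a normal
crossing divisor. A ray with primitive generator $u$ gives a component $D_u$ with
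$D_u^\circ=\{g^u\neq0\}/u(\CC^*)$.

\medskip\noindent
{\bf Kouchnirenko's formula} (\cite{K,Kh}). Suppose that neither a Laurent polynomial
$g$ on a $d$-dimensional torus nor any of its face truncations has a critical zero. Then
$\chi(\{g\ne0\})$ is $(-1)^d$ times the normalized $d$-dimensional volume of the Newton
polytope of $g$.

\medskip
For $I\subset[n]$ define $\rho_I:\CC\times\CC^{[n]\setminus I}\to\CC^n$, with coordinates
$z$ and $z_j$ on the source, by
\[
x_i=z^{\omega_i}\quad(i\in I),\qquad x_j=z^{\omega_j}z_j\quad(j\notin I).
\]
The \emph{slice} $\Sigma_I$ is the image under $\rho_I$ of the Milnor fiber of the
function $z$ at the origin. Thus $\Sigma_I$ is an ellipsoid in an affine plane
$\{x_i=c^{\omega_i},\ i\in I\}$, and it can be taken arbitrarily close to $0$.

\begin{proposition}\label{topological}
If $f$ is non-degenerate, then $\int_{\Sigma_I}\mu\,d\chi=m_I$.
\end{proposition}

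\begin{proof}
Let $\tau$ be a $V$-facet with data $S,a,K$. The torus $O_\tau=(\CC^*)^S/a(\CC^*)$ has
cocharacter lattice $L_\tau$ and splits as $(\CC^*)^K\times X'$. Let
$p_\tau:O_\tau\to(\CC^*)^K\subset\CC^n$ be the projection. Divide $f_\tau$ by a monomial
of the same $a$-degree in the variables $x_j$, $j\in S\setminus K$. This gives a function
on the part of $O_\tau$ over a neighborhood of $0$. Let $W_\tau$ be the set where it is
non-zero.

\medskip\noindent
\emph{Step 1. For all $x$ near $0$,}
\begin{equation}\label{mu}
\mu(x)=\sum_{\tau\text{ contributes to }t_0}\chi\bigl(W_\tau\cap p_\tau^{-1}(x)\bigr).
\end{equation}
Both sides vanish if $f(x)\ne0$, because $f$ is zero on $\CC^{K(\tau)}$. Let $f(x)=0$.
The zeta function $\zeta_{f,x}$ is the product of the zeta functions of the pieces
$\mathcal F_x\cap(\CC^*)^S$, $S\subset[n]$. Such a piece is empty if
$\Gamma\cap\RR^S=\emptyset$. Otherwise we apply A'Campo's formula to a toric resolution
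$q$ of $f|_{\CC^S}$.

The strict transform has multiplicity $1$, so it does not contribute to $t_0\ne1$.
Consider a ray $a$ of positive multiplicity, and let $\sigma$ be the face of
$\Gamma\cap\RR^S$ that it supports. If $\sigma$ is a facet, then it is a $V$-facet,
$D_a^\circ=W_\sigma$, and the multiplicity is $N(\sigma)$. Every $V$-facet with
$S(\sigma)=S$ arises once in this way. If $\sigma$ is not a facet, choose an integer
covector $a'$ that is constant on $\sigma$ and not proportional to $a$. It vanishes on
the recession cone of $\sigma$, so $a'_i=0$ whenever $a_i=0$. Hence $a'(\CC^*)$ acts on
$D_a^\circ\cap q^{-1}(x)$ without fixed points, and this set has Euler characteristic
$0$. This proves \eqref{mu}.

\medskip\noindent
\emph{Step 2. For every $V$-facet $\tau$,}
\begin{equation}\label{chi}
\chi\bigl(W_\tau\cap p_\tau^{-1}(\Sigma_I)\bigr)=(-1)^{\dim\tau-|I|}\,w_I(\tau).
\end{equation}
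Both sides vanish unless $I\subset K$. Assume this inclusion, and put $d=\dim\tau-|I|$.
The formulas for $\rho_I$ define a homomorphism to $O_\tau$ from the
$(d+1)$-dimensional torus
\[
X=\CC^*\times(\CC^*)^{K\setminus I}\times X'.
\]
Let $g$ be the pull-back of the function defining $W_\tau$, and let
$q=(z,(z_j)_{j\in K\setminus I})$. The left side of \eqref{chi} is the Euler
characteristic of the part of $\{g\ne0\}$ lying over the Milnor fiber of $z$.

A cocharacter of $X$ is a pair $(k,u)\in\ZZ\times L_\tau$ with $u_I=k\omega_I$. It has
$q(k,u)>0$ exactly when $k>0$ and $u_j>k\omega_j$ for $j\in K\setminus I$. In that case
the face $\sigma=\tau^u$ is compact, and $\pi_I$ is injective on its affine span by (G).
Thus $g^{(k,u)}$ is obtained from $f_\sigma$ by an injective affine change of exponents.
Consequently neither $g^{(k,u)}$ nor its face truncations have critical zeros, and $g$
has a toric resolution.

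Apply A'Campo's formula to $\varphi=z$ at the origin. The left side of \eqref{chi}
becomes
\[
\sum k\,\chi\bigl(D^\circ_{(k,u)}\bigr),
\]
summed over the rays of the fan with $q(k,u)>0$. By Kouchnirenko's formula, a term is
zero unless $\dim\sigma=d$, that is, unless $u/k$ satisfies \eqref{slice}. Conversely,
every solution of \eqref{slice} spans a ray of the normal fan of $g$, and so occurs in
the sum.

For such a ray, $D^\circ_{(k,u)}$ lies in a $d$-dimensional torus whose character lattice
is the kernel of $(k,u)$. Forgetting the exponent of $z$ embeds this lattice into
$L_\tau^*/\ZZ^I$. The index of the embedding is $k$, because $(k,u)$ is primitive. The
Newton polytope of $g^{(k,u)}$ goes to a translate of $\pi_I\sigma$. Therefore
$k\,\chi(D^\circ_{(k,u)})=(-1)^d\Vol(\pi_I\sigma)$, which proves \eqref{chi}.

\medskip
Integrating \eqref{mu} over $\Sigma_I$ and using \eqref{chi} gives the proposition.
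\end{proof}

\begin{example}
The polynomial $f=x_3^6+x_2^4x_3^5+(x_1^2+x_4^2)x_2^{13}x_3^2$ from
\cite[Section 7]{ELT} has the pole $-1/3$. The eigenvalue $t_0=\exp(-2\pi i/3)$ is not
seen by $\mu$ at the origin or at generic points of coordinate planes. For
$\omega_1>\omega_4$ we find $m_{\{1\}}=1-1+2=2$. Accordingly, the slice $\Sigma_{\{1\}}$
meets the two lines $x_2=x_3=0$, $x_4=\pm\sqrt{-1}\,x_1$, which carry this eigenvalue.
\end{example}

\section{The monodromy conjecture for arbitrary $n$}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
The poles of $\Ztop$ are rational, and an integer pole gives the trivial eigenvalue $1$.
Let $s_0=-\alpha$ be a pole that is not an integer, and let $t_0=\exp(2\pi is_0)$. By
Corollary \ref{local}, there is a diagonal simplex $M$ with $\alpha_M=\alpha$ and
$Z_M\ne0$. By Theorem \ref{fake} and Lemma \ref{stanley}, $h(E_M)>0$.

Let $I_0$ be the set of infinite vertices of $M$, and put
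\[
q=\sum_{v\in M}\bigl(\lambda_v-\lfloor\lambda_v\rfloor\bigr)v
=\one-\sum_{v\in M}\lfloor\lambda_v\rfloor v.
\]
This is a box point with $\ell(q)\equiv\alpha\pmod\ZZ$ and $E(q)\cup I_0=E_M$. So one
term on the left side of Proposition \ref{count} is positive. The other terms are
non-negative by Lemma \ref{stanley}. Hence $m_I\ne0$ for some $I$.

By Proposition \ref{tropical}, $t_0$ is a tropical nearby monodromy eigenvalue of
$\Gamma$. By Proposition \ref{topological}, $\mu(x)\ne0$ at some point $x$ of the slice
$\Sigma_I$, which is arbitrarily close to the origin. Thus $t_0$ is a monodromy
eigenvalue of $f$ at $x$.
\end{proof}

\section{Appendix: some elements of face rings}

\begin{proof}[Proof of Lemma \ref{poly}]
The term of $G$ in $\int y^Fb$ has at most simple poles, along the hyperplanes spanned
by the walls $W=G\setminus\{v\}$. If $W$ lies in a coordinate hyperplane, then
$F\not\subset W$. So $(y^F)_G$ is zero or divisible by $y_{v,G}$, and there is no pole
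along this wall.

Otherwise $W$ is a wall of exactly one other maximal simplex $G'=W\cup\{v'\}$. Then
$|\det G|\,y_{v,G}=-|\det G'|\,y_{v',G'}$, since both sides equal $\pm\det(W,\nu)$ and
$v,v'$ lie on opposite sides of $W$. On the hyperplane spanned by $W$ we have
$y_{w,G}=y_{w,G'}$ for all vertices $w$. So the two residues cancel. The rational
function $\int y^Fb$ thus has no poles.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stanley}]
The argument is that of Kouchnirenko \cite{K} and Stanley \cite{St1}, written with Koszul
complexes. We may assume $E\in\Delta$. For $\supp E\subset S\subset[n]$ and
$K\subset S\setminus\supp E$, let $A(S,K)$ be the span of the monomials whose variables
form a simplex $F\in\Delta$ with
\[
E\subset F\subset\RR^S,\qquad K\subset\supp F.
\]
This is an ideal in the face ring of the restriction of $\Delta$ to $\RR^S$. The $j$-th
coordinate is non-zero at every vertex occurring in $\theta_j$. So
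\[
C(S,K)=\bigoplus_{H\subset S}A(S,K\cap H)\,dx_H,\qquad
d=\sum_{j\in S}\theta_j\,dx_j\wedge
\]
is a complex, graded by $|H|$. We claim that its cohomology is concentrated in degree
$|S|$ and has dimension $\sum_{H\subset K}(-1)^{|H|}n_E(S\setminus H)$.

Let first $K=\emptyset$. The module $A(S,\emptyset)$ is isomorphic to the face ring of
the closed star of $E$ in a triangulation of an $(|S|-1)$-simplex. This ring is
Cohen--Macaulay by Reisner's theorem. The $\theta_j$, $j\in S$, form a linear system of
parameters for it, as the vertices of every simplex are linearly independent. So they
form a regular sequence, and the dimension of the quotient is the number $n_E(S)$ of
maximal simplices \cite[Chapters II and III]{St2}. Since $C(S,\emptyset)$ is their
Koszul complex, the claim holds.

For $i\in S\setminus(K\cup\supp E)$, setting $y_v=0$ for all $v$ with $v_i\ne0$ in the
summands with $i\in H$ gives an exact sequence of complexes
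\[
0\to C(S,K\cup\{i\})\to C(S,K)\to dx_i\wedge C(S\setminus\{i\},K)\to0.
\]
By induction on $|K|$, the last two have cohomology only in degree $|S|$. The first has
no terms in higher degree. The long exact sequence now proves the claim for
$K\cup\{i\}$.

Take $S=[n]$ and $K=[n]\setminus\supp E$. The top cohomology is
\[
A([n],K)\Big/\sum_i\theta_i\,A\bigl([n],K\setminus\{i\}\bigr),
\]
and its dimension is $h(E)$. So $h(E)\ge0$. If $F\supset E$ is an interior simplex, then
$y^F\in A([n],K)$. If moreover $h(E)=0$, then $y^F$ lies in the denominator, which is
contained in $\sum_i\theta_i\,y^EA$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} N. A'Campo, \emph{La fonction z\^eta d'une monodromie}, Comment. Math.
Helv. 50 (1975), 233--248.

\bibitem{Al} P. Aluffi, \emph{Segre classes as integrals over polytopes}, J. Eur. Math.
Soc. 18 (2016), 2849--2863.

\bibitem{At} C. A. Athanasiadis, \emph{Flag subdivisions and $\gamma$-vectors}, Pacific
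J. Math. 259 (2012), 257--278.

\bibitem{Ba} A. Barvinok, \emph{Integer points in polyhedra}, European Mathematical
Society, 2008.

\bibitem{BV} B. Bories, W. Veys, \emph{Igusa's $p$-adic local zeta function and the
monodromy conjecture for non-degenerate surface singularities}, Mem. Amer. Math. Soc.
242 (2016).

\bibitem{Br} M. Brion, \emph{The structure of the polytope algebra}, Tohoku Math. J. 49
(1997), 1--32.

\bibitem{DRS} J. A. De Loera, J. Rambau, F. Santos, \emph{Triangulations}, Springer,
2010.

\bibitem{DL} J. Denef, F. Loeser, \emph{Caract\'eristiques d'Euler--Poincar\'e,
fonctions z\^eta locales et modifications analytiques}, J. Amer. Math. Soc. 5 (1992),
705--720.

\bibitem{Di} A. Dimca, \emph{Sheaves in topology}, Springer, 2004.

\bibitem{E1} A. Esterov, \emph{The ring of local tropical fans and tropical nearby
monodromy eigenvalues}, arXiv:1807.00609.

\bibitem{E2} A. Esterov, \emph{The monodromy conjecture for high order poles, and norms
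of residue antiderivatives}, arXiv:2610.22111.

\bibitem{ELT} A. Esterov, A. Lemahieu, K. Takeuchi, \emph{On the monodromy conjecture
for non-degenerate hypersurfaces}, J. Eur. Math. Soc. 24 (2022), 3873--3949.

\bibitem{ELTc} A. Esterov, A. Lemahieu, K. Takeuchi, corrigendum to \cite{ELT}, as cited
in \cite{E2}.

\bibitem{Kh} A. G. Khovanskii, \emph{Newton polyhedra and toroidal varieties}, Funct.
Anal. Appl. 11 (1977), 289--296; \emph{Newton polyhedra and the genus of complete
intersections}, ibid. 12 (1978), 38--46.

\bibitem{K} A. G. Kouchnirenko, \emph{Poly\`edres de Newton et nombres de Milnor},
Invent. Math. 32 (1976), 1--31.

\bibitem{LPS} M. Larson, S. Payne, A. Stapledon, \emph{The local motivic monodromy
conjecture for simplicial nondegenerate singularities}, arXiv:2209.03553.

\bibitem{LPS2} M. Larson, S. Payne, A. Stapledon, \emph{Resolutions of local face
modules, functoriality, and vanishing of local $h$-vectors}, arXiv:2209.03543.

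\bibitem{LV} A. Lemahieu, L. Van Proeyen, \emph{Monodromy conjecture for nondegenerate
surface singularities}, Trans. Amer. Math. Soc. 363 (2011), 4801--4829.

\bibitem{L1} F. Loeser, \emph{Fonctions d'Igusa $p$-adiques et polyn\^omes de
Bernstein}, Amer. J. Math. 110 (1988), 1--21.

\bibitem{L2} F. Loeser, \emph{Fonctions d'Igusa $p$-adiques, polyn\^omes de Bernstein,
et poly\`edres de Newton}, J. Reine Angew. Math. 412 (1990), 75--96.

\bibitem{MT} Y. Matsui, K. Takeuchi, \emph{Milnor fibers over singular toric varieties
and nearby cycle sheaves}, Tohoku Math. J. 63 (2011), 113--136.

\bibitem{Q} M. H. Quek, \emph{Around the motivic monodromy conjecture for non-degenerate
hypersurfaces}, arXiv:2208.02566.

\bibitem{Se} F. Selyanin, \emph{B-facets in dimension 4}, arXiv:2509.19118.

\bibitem{St1} R. P. Stanley, \emph{Subdivisions and local $h$-vectors}, J. Amer. Math.
Soc. 5 (1992), 805--851.

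\bibitem{St2} R. P. Stanley, \emph{Combinatorics and commutative algebra}, 2nd ed.,
Birkh\"auser, 1996.

\bibitem{Sp} A. Stapledon, \emph{Formulas for monodromy}, Res. Math. Sci. 4 (2017),
arXiv:1405.5355.

\bibitem{V} A. N. Varchenko, \emph{Zeta-function of monodromy and Newton's diagram},
Invent. Math. 37 (1976), 253--262.

\end{thebibliography}
\end{document}
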